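\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{{\R^n}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\abs}[1]{\lvert#1\rvert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Symmetry for Anisotropic Fractional Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Positive solutions of semilinear equations for the anisotropic fractional Laplacian are shown to be even and non-increasing on rays. This holds in bounded origin-symmetric convex domains and, under a moment condition and after a translation, in $\rn$. The nonlinearity is a power series whose coefficients, apart from the linear one, are non-negative. No reflection symmetry, minimality or stability is assumed. For the Laplacian, positive solutions in a bounded convex domain are shown to inherit every isometry of the domain and, if the domain is centrally symmetric, to have exactly one critical point.
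\end{abstract}

\bigskip

For an origin-symmetric convex body $K\subset\rn$, where $n\ge2$, and $0<s<2$, the anisotropic fractional Laplacian is
$$L_{s,K}\,u(x)=\operatorname{p.v.}\int_\rn\frac{u(x)-u(y)}{\norm{x-y}_K^{n+s}}\,dy.$$
For $s<1$, the value of its quadratic form at an indicator function $\one_E$ is the anisotropic fractional perimeter $P_s(E,K)$ of Ludwig \cite{Ludwig}, who asked for the sets that minimize $P_s(\cdot,K)$ at given volume. In the Euclidean case they are balls \cite{FrankSeiringer}. Kreuml \cite{Kreuml} studied unconditional bodies $K$ by Steiner symmetrization, and Cai \cite{Cai} found a necessary condition for a convex body to be a minimizer. A general body $K$, however, has no hyperplane of symmetry. Neither symmetrization nor moving planes can then be used, and even central symmetry is out of reach of these methods.

The same obstacle appears for the equation
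\begin{equation}\label{pde}
L_{s,K}\,u=F(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ in }\rn\setminus\Omega .
\end{equation}
We remove it for bounded solutions and nonlinearities of the form
\begin{equation}\label{series}
F(t)=g(t)-\lambda t,\qquad g(t)=\sum_{j=0}^\infty a_jt^j,\qquad \lambda,\,a_j\ge0,
\end{equation}
where the radius of convergence is always assumed to exceed $\sup u$. Examples are the positive multiples of $e^t$, $\sinh t$, $te^{t^2}$ and $(1-t)^{-2}$, and the functions $t^p-\lambda t$ for integers $p\ge2$. In Section~\ref{dirichlet}, we show that if $\Omega$ is bounded, convex and origin-symmetric, then every bounded solution of \eqref{pde} satisfies
$$u(-x)=u(x)\quad\text{ and }\quad u(tx)\ge u(x)\ \text{ for }0\le t\le1.$$
In Section~\ref{entire}, the corresponding result is obtained for $\Omega=\rn$. It applies to anisotropic fractional Schr\"odinger equations and, for integer exponents, to the Euler--Lagrange equation of the anisotropic fractional $L^2$ Sobolev inequality.

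The result seems to be new also for the classical problem
\begin{equation}\label{classical}
-\Delta u=F(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
For Lipschitz $F$, Gidas, Ni \& Nirenberg \cite{GNN} and Berestycki \& Nirenberg \cite{BN} proved that solutions inherit the hyperplane reflections of a convex domain (see \cite{CLO} for Riesz potentials). Their theorems give no information for a general parallelepiped, or for a domain whose only symmetries are rotations. For convex domains in the plane, Lin \cite{Lin} proved uniqueness of least energy solutions for $F(t)=t^p$, and Cabr\'e \& Chanillo \cite{CC} proved that semi-stable solutions have a single critical point if the boundary has positive curvature. See \cite{Grossi} for a survey on the number of critical points. In $\rn$, Bugiera, Lenzmann \& Sok \cite{BLS} used the Fourier transform to prove evenness of ground states for a class of anisotropic operators and odd integer powers.

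In Section~\ref{dirichlet}, we show that for $F$ as in \eqref{series}, every solution of \eqref{classical} in a bounded convex domain is invariant under \emph{all} isometries of the domain. If the origin is the only point fixed by all of them, then
$$x\cdot\nabla u(x)<0\quad\text{ for }x\ne0.$$
In particular, in every dimension, all solutions of the Gelfand problem $-\Delta u=c\,e^u$ with $c>0$ in an origin-symmetric convex domain, stable or not, are even and have exactly one critical point.

In the proofs, a solution is represented by a random field on a random tree. Because $g$ is a power series with non-negative coefficients, the solution cancels from the conditional laws of this field, and only convex interactions remain. We show that such a field is determined by its tree. The link between fixed point equations and Markov fields on trees is classical (see Zachary \cite{Zachary} and, for continuous variables on regular trees, Lacker \& Zhang \cite{LZ}). The uniqueness proof adapts the coupling argument of Funaki \& Spohn \cite{FS} for convex gradient fields on $\mathbb Z^d$.

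The restriction \eqref{series} is needed for the method. Non-integer powers are not covered, nor are the step nonlinearities that correspond to sets. So the isoperimetric problem from \cite{Ludwig} is not settled here.

\section{Preliminaries}

By Pr\'ekopa's Theorem, marginals of log-concave densities are log-concave (cf.~\cite{BL}). We also use the following results of Borell \cite{Borell}. Weak limits of log-concave probability measures are log-concave. A log-concave measure on $\rn$ that is not concentrated on a hyperplane has a log-concave density. Gaussian measures on separable Banach spaces are log-concave.

A closed group $\Gamma\subset O(n)$ is called \emph{centered} if the origin is the only point fixed by all of its elements. Averaging over $\Gamma$ shows that a $\Gamma$-invariant convex function on a convex subset of $\rn$ or of $\rn\times\rn$ is then minimal at the origin. We write $\varphi_\Sigma$ for the centered Gaussian density with covariance matrix $\Sigma$.

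A network is a locally finite graph whose vertices and oriented edges carry marks from Polish spaces. A random connected network with root $o$ is \emph{unimodular} if it satisfies the Mass Transport Principle
\begin{equation}\label{mtp}
\E\sum_v\Phi(o,v)=\E\sum_v\Phi(v,o)
\end{equation}
for all measurable $\Phi\ge0$ defined on isomorphism classes of networks with two distinguished vertices. We refer to Aldous \& Lyons \cite{AL} for the following facts. It suffices to check \eqref{mtp} for $\Phi$ supported on adjacent pairs $v\sim o$. Unimodularity is preserved under local weak limits, under adding i.i.d.\ marks, and under changing the marks by a measurable rule that does not involve the root. A set of vertices defined by such a rule is called \emph{invariant}. An invariant set that a.s.\ contains the root a.s.\ contains every vertex, and in an infinite network an invariant set is a.s.\ empty or infinite.

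We tacitly use i.i.d.\ uniform labels to enumerate vertices. If $X$ is a further marking of a network $T$ and $(T,X)$ is unimodular, then by \eqref{mtp} the conditional law of $X$ given $T$ does not depend on the root. Hence the conditionally independent coupling of two such markings is again unimodular.

Finally, every unimodular network whose underlying graph is a tree is the local weak limit of finite networks rooted at uniformly chosen vertices (Elek \& Lippner \cite{EL}; Benjamini, Lyons \& Schramm \cite{BLS}).

\section{Gibbs Fields on Trees}

We work in two settings.
\begin{itemize}
\item[(B)] The set $\Omega\subset\rn$ is open, bounded and convex, and $\cV$ is the space of convex functions $V:\Omega\times\Omega\to\R$ with locally uniform convergence.
\item[(G)] The set $\Omega$ is $\rn$, and $\cV$ is the space of functions $V(x,y)=-\log\varphi_\Sigma(x-y)$ with $\Sigma$ positive definite.
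\end{itemize}
The transpose of $V$ is the function $(x,y)\mapsto V(y,x)$. A \emph{potential tree} is a unimodular random tree $T$ with $\deg o\ge1$ and $\E\deg o<\infty$ whose oriented edges carry marks $V_{vw}\in\cV$, where $V_{wv}$ is the transpose of $V_{vw}$. We write $\E_*$ for the expectation when the law is biased by $\deg o$ and $w$ is a uniformly chosen neighbor of $o$, that is,
$$\E_*\,\Phi(o,w)=\frac1{\E\deg o}\ \E\sum_{w\sim o}\Phi(o,w).$$

Let $\varepsilon\ge0$. An \emph{$\varepsilon$-Gibbs field} on $T$ is a family of vertex marks $X_v\in\Omega$ such that $(T,X)$ is unimodular and, given $T$ and $(X_v)_{v\ne o}$, the point $X_o$ has density proportional to $e^{-U}$ on $\Omega$, where
$$U(x)=\sum_{w\sim o}\Big(V_{ow}(x,X_w)+\frac\varepsilon2\abs x^2\Big).$$
By \eqref{mtp}, the corresponding property then holds at every vertex. Resampling first $X_o$ and then $X_w$ shows that $(X_o,X_w)$ has a density given $T$. So $\nabla V_{ow}(X_o,X_w)$ exists a.s. For $\varepsilon=0$, we speak of a Gibbs field.

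A \emph{size} is a measurable function $N:\cV\to[0,\infty)$ that is invariant under transposition. In (G), we only use the size $N=\norm{\Sigma^{-1}}$. A field $X$ is \emph{tame} for $N$ if
\begin{align*}
&\E_*\big[\one_{\{N(V_{ow})\le M\}}\,\abs{\nabla V_{ow}(X_o,X_w)}\big]<\infty\ \text{ for all }M&&\text{in (B)},\\
&\E_*\abs{X_o}^2<\infty&&\text{in (G)}.
\end{align*}
For two fields $X$ and $X'$ on the same tree, we set $Z_v=X_v-X'_v$ and
$$J_{vw}=\big(\nabla_1V_{vw}(X_v,X_w)-\nabla_1V_{vw}(X'_v,X'_w)\big)\cdot Z_v,$$
where $\nabla_1$ is the gradient in the first variable. Since $V_{vw}$ is convex,
\begin{equation}\label{monotone}
J_{vw}+J_{wv}=\big(\nabla V_{vw}(X_v,X_w)-\nabla V_{vw}(X'_v,X'_w)\big)\cdot(Z_v,Z_w)\ge0.
\end{equation}

\begin{lemma}\label{coupling}
Let $X$ be a Gibbs field and $X'$ an $\varepsilon$-Gibbs field on $T$, both tame for $N$. If for some $M_0$ the edges with $N>M_0$ a.s.\ form only finite clusters, then there is a unimodular coupling $(T,X,X')$ such that
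\begin{equation}\label{main}
\E_*(J_{ow}+J_{wo})\le2\varepsilon\,\E_*(X'_o\cdot Z_o).
\end{equation}
\end{lemma}

\begin{proof}
The laws of unimodular couplings form a non-empty set, which is tight and closed. So we can choose a coupling that minimizes $\E\abs{Z_o}^2$. By tameness,
\begin{equation}\label{integrable}
\E_*\big[\one_{\{N(V_{ow})\le M\}}\abs{J_{ow}}\big]<\infty
\end{equation}
for every $M$.

Let $A$ be an invariant set of vertices that is determined by $T$. Assume that each vertex of $A$ has degree at most $M$ and meets only edges with $N\le M$. We first show that
\begin{equation}\label{local}
\E\big[\one_A(o)\,\big(\nabla U(X_o)-\nabla U'(X'_o)\big)\cdot Z_o\big]\le0,
\end{equation}
where $U$ and $U'$ belong to $X$ and $X'$.

Give the vertices new i.i.d.\ uniform labels. If $v\in A$ has a smaller label than its neighbors, select it with probability $(1+\deg v)/(1+M)$. Then each vertex of $A$ is selected with probability $1/(1+M)$, and no two selected vertices are adjacent. At each selected vertex, apply one Metropolis step to both fields, with the same proposed increment $\delta\xi$, where $\xi$ is standard Gaussian. For $X$ at the root, this means that the move from $x$ to $x+\delta\xi$ is rejected with probability $b+r$, where
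$$b=\one_{\{x+\delta\xi\notin\Omega\}},\qquad r=\one_{\{x+\delta\xi\in\Omega\}}\big(1-e^{U(x)-U(x+\delta\xi)}\big)_+.$$
Define $b'$ and $r'$ in the same way for $X'$. A single step preserves the law of each field given $T$. The same then holds for finitely many steps and, by passing to the limit, for all steps together. So we obtain another unimodular coupling, and minimality gives
\begin{equation}\label{variation}
0\le\E\big[\one_A(o)\big(-2\delta\,(\xi\cdot Z_o)(b+r-b'-r')+\delta^2\abs\xi^2(b+r+b'+r')\big)\big].
\end{equation}
Since $\Omega$ is open, the second summand contributes $o(\delta^2)$ as $\delta\to0^+$.

The terms with $b$ and $b'$ occur only in (B). Let $x,x'\in\Omega$ and let $\nu$ be the outer unit normal of $\Omega$. By convexity, $(x'-y)\cdot\nu(y)\le0$ for $y\in\partial\Omega$. Using the Divergence Theorem twice, we get
\begin{align*}
\E\big[\xi\cdot(x'-x)\,\one_{\{x+\delta\xi\notin\Omega\}}\big]
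&=\delta\int_{\partial\Omega}\varphi_{\delta^2I}(y-x)\,(x'-x)\cdot\nu(y)\,dH^{n-1}(y)\\
&\le\delta\int_{\partial\Omega}\varphi_{\delta^2I}(y-x)\,(y-x)\cdot\nu(y)\,dH^{n-1}(y)\\
&=\delta\,\E\big[(n-\abs\xi^2)\,\one_{\{x+\delta\xi\in\Omega\}}\big].
\end{align*}
The last expectation is bounded and tends to $0$ for every $x\in\Omega$. Hence $b$ and $b'$ contribute at most $o(\delta^2)$ to the first summand in \eqref{variation}.

Next, $r/\delta\to(\xi\cdot\nabla U(X_o))_+$ a.s. In (G), the function $U$ is quadratic with bounded Hessian on $\{o\in A\}$, so the convergence holds in $L^2$ on this event. In (B), integration along segments gives
$$\int_{\Omega\cap(\Omega-h)}\big(e^{-U(x)}-e^{-U(x+h)}\big)_+\,dx\le\int_\Omega(h\cdot\nabla U(x))_+\,e^{-U(x)}\,dx$$
for $h\in\rn$. Thus on $\{o\in A\}$ the expectation of $r/\delta$ is at most that of its limit, and Scheff\'e's Lemma gives convergence in $L^1$. The same applies to $r'$. Note that $Z_o$ is bounded in (B) and square integrable in (G), and that $\E[\xi\,(\xi\cdot a)_+]=a/2$ for $a\in\rn$. The extra factor $\xi$ is harmless, since the above estimates hold for each fixed $\xi$. Dividing \eqref{variation} by $\delta^2$, we obtain \eqref{local}.

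Now fix $M_1\ge M_0$ and call an edge large if $N>M_1$ and small otherwise. Let $A_M$ be the set of vertices $v$ such that all vertices in the cluster of large edges containing $v$ have degree at most $M$ and meet only edges with $N\le M$. Since the clusters are finite, $A_M$ increases to the set of all vertices. The ends of a large edge lie either both in $A_M$ or both outside. So \eqref{mtp}, \eqref{monotone} and \eqref{integrable} imply that
$$\E_*\big[\one_{A_M}(o)\one_{\{ow\text{ large}\}}J_{ow}\big]=\tfrac12\,\E_*\big[\one_{A_M}(o)\one_{\{ow\text{ large}\}}(J_{ow}+J_{wo})\big]\ge0.$$
Combined with \eqref{local}, this gives
$$\E_*\big[\one_{A_M}(o)\one_{\{ow\text{ small}\}}J_{ow}\big]\le\varepsilon\,\E_*\big[\one_{A_M}(o)\,X'_o\cdot Z_o\big].$$
By \eqref{integrable}, we can let $M\to\infty$. Using \eqref{mtp} once more, we get
$$\E_*\big[\one_{\{ow\text{ small}\}}(J_{ow}+J_{wo})\big]\le2\varepsilon\,\E_*(X'_o\cdot Z_o).$$
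As $M_1\to\infty$, inequality \eqref{main} follows by monotone convergence.
\end{proof}

The next lemma provides a field for comparison.

\begin{lemma}\label{reference}
Let $T$ be a potential tree.
\begin{itemize}
\item[\rm(i)] In {\rm(B)}, let $\Omega$ and all marks be invariant under a centered group $\Gamma$. Then there is a Gibbs field $X'$ on $T$, tame for some size, such that the law of $X'_o$ under $\E_*$ is a mixture of $\,\Gamma$-invariant log-concave densities that are positive on $\Omega$.
\item[\rm(ii)] In {\rm(G)}, let $\varepsilon>0$. Then there is a tame $\varepsilon$-Gibbs field $X'$ on $T$ such that the law of $X'_o$ under $\E_*$ is a mixture of centered Gaussian measures.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\varepsilon=0$ in (i). Choose finite networks $H_k$ that converge locally to $T$, with $\Gamma$-invariant marks in (i). We may assume that they are simple graphs without isolated vertices and that opposite edges carry transposed marks. On $H_k$, sample $X'\in\Omega^{H_k}$ with density proportional to $e^{-W}$, where
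$$W(x)=\sum_{\{v,w\}}\Big(V_{vw}(x_v,x_w)+\frac\varepsilon2\big(\abs{x_v}^2+\abs{x_w}^2\big)\Big)$$
and the sum is over the edges. Add the law $p_v$ of $X'_v$ as a further mark.

In (i), the density $p_v$ is log-concave and $\Gamma$-invariant, and hence non-increasing on rays. So it gives mass at least $t^n$ to $t\,\Omega$ for $0<t<1$. In (ii), the measure $p_v$ is a centered Gaussian with covariance at most $\varepsilon^{-1}I$. In both cases the $p_v$ are uniformly tight in $\Omega$. Hence a subsequence of $(H_k,p,X')$ converges to a unimodular network $(T,p,X')$.

The normalized density proportional to $e^{-U}$ depends continuously in $L^1$ on the marks $V_{ow}$ and $X'_w$. In (i), this follows by dominated convergence from $V\ge V(0,0)$. Thus the Gibbs property passes to the limit, also conditionally on $p$. Likewise, $X'_o$ has law $p_o$ given $(T,p)$. This proves (ii). In (i), the measure $p_o$ is log-concave and $\Gamma$-invariant, and by the Gibbs property it charges every open subset of $\Omega$. So it has a log-concave density that is positive on $\Omega$.

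It remains to prove tameness in (i). For $0<t<1$, a change of variables shows that on $H_k$ the expectation of $e^{W(X')-W(tX')}$ is at most $t^{-n\abs{H_k}}$. By Jensen's inequality,
$$\E\sum_{w\sim o}\big(V_{ow}(X'_o,X'_w)-V_{ow}(tX'_o,tX'_w)\big)\le2n\log(1/t).$$
The summands are non-negative and continuous, so this also holds on $T$. Divide by $1-t$ and let $t\to1^-$. By Fatou's lemma, $\E_*[z\cdot\nabla V_{ow}(z)]<\infty$ for $z=(X'_o,X'_w)$. Choose $\rho>0$ with $\{\abs\zeta\le\rho\}\subset\Omega\times\Omega$ and set $N(V)=\max_{\abs\zeta\le\rho}V(\zeta)-V(0)$. By convexity,
$$\rho\,\abs{\nabla V(z)}\le z\cdot\nabla V(z)+N(V).$$
Hence $X'$ is tame for $N$.
\end{proof}

\section{The Tree of a Solution}

In (B) or (G), let $m$ be a $\sigma$-finite measure on $\cV$ that is invariant under transposition. Let $g$ be as in \eqref{series}, and let $u:\Omega\to(0,\infty)$ be bounded and measurable with
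\begin{equation}\label{integral}
u(x)=\int_\cV\int_\Omega e^{-V(x,y)}\,g(u(y))\,dy\,dm(V)
\end{equation}
for a.e.\ $x\in\Omega$. Set $f=g(u)$ and assume that $uf\in L^1(\Omega)$ and $f\in L^2(\Omega)$, which is automatic in (B). Let $\norm{e^{-V}}$ denote the norm of the operator on $L^2(\Omega)$ with kernel $e^{-V}$.

We define a random tree $T$ with marks $V_{vw}$ and $X_v$ by the following rules.
\begin{itemize}
\item The root has position $X_o\in dx$ and $j+1$ children with probability $c\,\frac{a_j}{j+1}\,u(x)^{j+1}\,dx$, where $c$ is a normalizing constant.
\item Any other vertex with position $x$ has $j$ children with probability $a_ju(x)^j/f(x)$.
\item For the children $w$ of a vertex $v$ with position $x$, the pairs $(V_{vw},X_w)$ are independent with law $u(x)^{-1}e^{-V(x,y)}f(y)\,dm(V)\,dy$.
\end{itemize}
The last law is a probability measure by \eqref{integral}.

\begin{lemma}\label{tree}
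The tree $T$ is a potential tree, $X$ is a Gibbs field on $T$, and
\begin{equation}\label{edge}
\E\sum_{w\sim o}\Phi(V_{ow},X_o,X_w)=c\int_\cV\int_\Omega\int_\Omega\Phi(V,x,y)\,e^{-V(x,y)}f(x)f(y)\,dx\,dy\,dm(V)
\end{equation}
for measurable $\Phi\ge0$. In particular, the density of $X_o$ under $\E_*$ is proportional to $uf$. Moreover, the following statements hold.
\begin{itemize}
\item[\rm(i)] If $N$ is a size and $\int_{\{N>1\}}\norm{e^{-V}}\,dm<\infty$, then for large $M$ the edges with $N>M$ a.s.\ form only finite clusters.
\item[\rm(ii)] If $T$ is infinite, then a.s.\ the points $X_v$ are dense in $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Summing over the $j+1$ children of the root cancels the factor $1/(j+1)$, and the chosen edge cancels one factor $u(x)$. This gives \eqref{edge}. It also shows that, given the marks of the edge $ow$ and of its ends, the trees on the two sides of this edge are independent and both follow the rule for non-root vertices. Since $m$ is invariant under transposition, this description is symmetric in $o$ and $w$. Thus $(T,X)$ is unimodular, and $\E\deg o=c\int_\Omega uf<\infty$.

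The root and its $j+1$ children have the joint density
$$c\,\frac{a_j}{j+1}\,\prod_{i=1}^{j+1}e^{-V_i(x,y_i)}f(y_i),$$
in which the powers of $u(x)$ have cancelled. The rest of the tree depends only on the $y_i$. Hence $X$ is a Gibbs field.

Let $B_M$ be the operator with kernel $\int_{\{N>M\}}e^{-V}dm(V)$. A non-root vertex at $x$ has on average $u(x)g'(u(x))/f(x)$ children. So the expected number of vertices at distance $\ell$ from $o$ that are joined to $o$ by edges with $N>M$ is
$$c\,\big\langle f,\,B_M\big(g'(u)B_M\big)^{\ell-1}f\big\rangle .$$
Under the assumption in (i), we have $\norm{B_M}\to0$ as $M\to\infty$. Since $g'(u)$ is bounded, the sum over $\ell$ is finite for large $M$. This proves (i).

For (ii), we may assume that $g$ is not constant, since otherwise $T$ is finite. Let $O\subset\Omega$ be an open ball. The probability $\eta(x)$ that a non-root vertex at $x$ has a child in $O$ is positive for a.e.\ $x$. So for some $k$ the invariant set $\{v:\eta(X_v)\ge1/k\}$ contains the root. If $T$ is infinite, this set is a.s.\ infinite. We explore $T$ generation by generation and conclude from the conditional Borel--Cantelli Lemma that some $X_v$ lies in $O$. It suffices to consider countably many balls.
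\end{proof}

\section{Integral Equations on Convex Sets}

\begin{theorem}\label{abstract}
In {\rm(B)}, let $u$ be a bounded positive solution of \eqref{integral}. Assume that $\int_\cV\norm{e^{-V}}\,dm<\infty$ and that for $m$-a.e.\ $V$ there is $\alpha>0$ such that $V(x,y)-\alpha\abs{x-y}^2$ is convex. If $\,\Omega$ and $m$-a.e.\ $V$ are invariant under a closed group $\Gamma\subset O(n)$, then $u\circ\phi=u$ a.e.\ for every $\phi\in\Gamma$.

If in addition $\Gamma$ is centered, then after a change on a null set $u$ is continuous and non-increasing on rays from the origin, and
\begin{equation}\label{mixture}
u\,g(u)=\int p\,d\mu(p)
\end{equation}
for a finite measure $\mu$ on the positive $\Gamma$-invariant log-concave densities on $\Omega$.
\end{theorem}

\begin{proof}
Let $(T,X)$ be the tree of $u$. Each $e^{-V}$ is bounded and unimodal on lines, so
$$N(V)=\norm{e^{-V}}^{-1}\int_\Omega\int_\Omega\abs{\nabla V}\,e^{-V}\,dx\,dy$$
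is finite. By \eqref{edge}, the field $X$ is tame for $N$.

Let $X'$ be any Gibbs field on $T$ that is tame for some size $N'$. We claim that $(T,X)$ and $(T,X')$ have the same law. Both fields are tame for $\max\{N,N'\}$. By Lemma~\ref{tree}\,(i) and Lemma~\ref{coupling} with $\varepsilon=0$, there is a unimodular coupling with $J_{ow}+J_{wo}=0$ a.s. Since
$$J_{ow}+J_{wo}\ge2\alpha\,\abs{Z_o-Z_w}^2,$$
the vector $Z_v=Z$ does not depend on $v$. If $T$ is infinite, then $\overline\Omega-Z\subset\overline\Omega$ by Lemma~\ref{tree}\,(ii). Since $\Omega$ is bounded, $Z=0$ and $X=X'$. If $T$ is finite, then resampling all vertices in turn is a Markov kernel on $\Omega^T$ with positive density. It has at most one invariant probability measure, so $X$ and $X'$ have the same law given $T$. This proves the claim.

For $\phi\in\Gamma$, we apply the claim to $X'_v=\phi X_v$ and obtain that $u\,g(u)$ is invariant under $\phi$. Since $t\mapsto t\,g(t)$ is strictly increasing, so is $u$.

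If $\Gamma$ is centered, we apply the claim to the field from Lemma~\ref{reference}\,(i) and obtain \eqref{mixture} a.e. Since $u$ is bounded, Fatou's lemma gives $\int p(0)\,d\mu(p)<\infty$. Each $p$ is continuous and non-increasing on rays. By dominated convergence, the same is true for the right side of \eqref{mixture} and therefore for $u$.
\end{proof}

\section{Dirichlet Problems}\label{dirichlet}

Let $Y$ be the L\'evy process with generator $-L_{s,K}$ and $Y_0=0$. Solutions of \eqref{pde} are understood in the sense of the Green operator of $L_{s,K}+\lambda$, that is,
\begin{equation}\label{green}
u(x)=\int_0^\infty e^{-\lambda t}\,\E\big[g(u(x+Y_t))\,;\ x+Y_r\in\Omega\text{ for }0\le r\le t\big]\,dt
\end{equation}
for a.e.\ $x\in\Omega$. For bounded $u$ and bounded convex $\Omega$, this is the usual notion of weak solution. Functions that agree a.e.\ are identified.

We use the well-known representation of $Y$ as a conditionally Gaussian process (cf.~\cite{MP}). Let $\gamma_i$ be independent standard Gaussian variables. Let $\{(\tau_i,w_i)\}$ be an independent Poisson process on $(0,\infty)\times\rn$ with intensity $(\E\abs{\gamma_1}^s)^{-1}\norm w_K^{-n-s}\,d\tau\,dw$. The points $(\tau_i,\gamma_iw_i)$ then have intensity $\norm w_K^{-n-s}\,d\tau\,dw$, and we can take
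$$Y_t=\sum_{\tau_i\le t}\gamma_iw_i.$$
Given the Poisson process, $Y$ is a centered Gaussian process with independent increments. Its covariance $\Sigma_t=\sum_{\tau_i\le t}w_i\otimes w_i$ is finite and positive definite for $t>0$.

\begin{theorem}\label{fractional}
Let $\Omega\subset\rn$ be open, bounded, convex and origin-symmetric, and let $F$ be as in \eqref{series}. Then every bounded solution of \eqref{pde} is even and non-increasing on rays from the origin, and $u\,g(u)$ is a mixture of even log-concave functions.
\end{theorem}

\begin{proof}
Fix $t>0$ and condition on the Poisson process. The series for $Y$ converges a.s.\ uniformly on $[0,t]$. Its law is a centered Gaussian measure whose support is the closed linear span, in the supremum norm, of the paths $w_i\one_{[\tau_i,t]}$ (cf.~\cite{Bogachev}). The bridge $\beta_r=Y_r-\Sigma_r\Sigma_t^{-1}Y_t$ is independent of $Y_t$. Hence the process started at $x$ and killed on leaving $\Omega$ has at time $t$ the density
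\begin{equation}\label{kernel}
\kappa(x,y)=\varphi_{\Sigma_t}(y-x)\,q(x,y),
\end{equation}
where
$$q(x,y)=\PP\big(x+\Sigma_r\Sigma_t^{-1}(y-x)+\beta_r\in\Omega\text{ for }0\le r\le t\big).$$
The condition in $q$ defines an origin-symmetric convex set of triples $(x,y,\beta)$. Since the law of $\beta$ is even and log-concave, $q$ is even and log-concave on $\Omega\times\Omega$.

Next, we show that $\kappa>0$. In every time interval the directions of the $w_i$ are dense in the unit sphere. So every path $r\mapsto r(y-x)/t$ belongs to the support of $Y$. Since $\Omega$ is open and convex, $\kappa(x,\cdot)$ is positive on a dense subset of $\Omega$ for each $x\in\Omega$. By log-concavity, it is positive on $\Omega$.

Thus $V=-\log\kappa$ is an even element of $\cV$, and by \eqref{kernel} the function $V(x,y)-\alpha\abs{x-y}^2$ is convex for $\alpha=(2\norm{\Sigma_t})^{-1}$. Let $m$ be the image under $V$ of the product of $e^{-\lambda t}dt$ and the law of the Poisson process. Then \eqref{green} becomes \eqref{integral}. Since the Green function is symmetric, this remains true when $m$ is averaged with its image under transposition. Finally, Young's inequality gives $\norm\kappa\le\int_{\Omega-\Omega}\varphi_{\Sigma_t}$. Hence
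$$\int_\cV\norm{e^{-V}}\,dm\le\int_0^\infty\PP(Y_t\in\Omega-\Omega)\,dt.$$
This is finite, because the density of $Y_t$ is $O(t^{-n/s})$ and $s<n$. The statement now follows from Theorem~\ref{abstract} with $\Gamma=\{\pm I\}$.
\end{proof}

For the Laplacian, we obtain all isometries and strict monotonicity.

\begin{theorem}\label{laplace}
Let $\Omega\subset\rn$ be open, bounded and convex, and let $F$ be as in \eqref{series}. Then every solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ of \eqref{classical} is invariant under every isometry of $\,\Omega$. If the origin is the only point fixed by all of these isometries, then $x\cdot\nabla u(x)<0$ for $x\in\Omega\setminus\{0\}$.
\end{theorem}

\begin{proof}
The isometries of $\Omega$ fix its centroid. So, w.l.o.g., they form a closed group $\Gamma\subset O(n)$. The Dirichlet heat kernel $\kappa_t$ of $\Omega$ is positive, symmetric and $\Gamma$-invariant. By Brascamp \& Lieb \cite{BL}, or by the argument for \eqref{kernel} with $\Sigma_r=2rI$, it is the product of $\varphi_{2tI}(y-x)$ and a log-concave function. Its operator norm is $e^{-\lambda_1t}$, where $\lambda_1>0$ is the first Dirichlet eigenvalue. Since
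$$u(x)=\int_0^\infty\int_\Omega e^{-\lambda t}\,\kappa_t(x,y)\,g(u(y))\,dy\,dt,$$
Theorem~\ref{abstract} shows that $u$ is $\Gamma$-invariant.

Let $\Gamma$ be centered and $x\ne0$. If $u(x)=u(0)$, then $u$ is constant on $[0,x]$ by monotonicity. Since $F$ is analytic, so is $u$. Hence $u$ would be constant on a whole chord of $\Omega$, which contradicts the boundary condition. Thus $u(x)<u(0)$. For the functions $p$ in \eqref{mixture} and $0<t<1$, log-concavity gives
$$p(tx)-p(x)\ge(1-t)\,p(x)\log\frac{p(0)}{p(x)}\ge0.$$
We integrate, divide by $1-t$ and let $t\to1^-$ to obtain
$$-x\cdot\nabla\big(u\,g(u)\big)(x)\ge\int p(x)\log\frac{p(0)}{p(x)}\,d\mu(p).$$
The right side is positive, since $0<p(x)<p(0)$ on a set of positive $\mu$-measure. This concludes the proof.
\end{proof}

\section{Solutions on the Whole Space}\label{entire}

Let $\Omega=\rn$, and let $F$ be as in \eqref{series} with $g(0)=0$. We assume that
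\begin{equation}\label{moment}
\int_\rn(1+\abs x^2)\,u\,g(u)\,dx<\infty.
\end{equation}
This holds if $u=O(\abs x^{-n-s})$. For $n\ge3$, it also holds for solutions of the Sobolev equation $L_{s,K}u=u^{(n+s)/(n-s)}$ with $u=O(\abs x^{s-n})$.

\begin{theorem}\label{whole}
If $u$ is a bounded solution of \eqref{pde} in $\rn$ that satisfies \eqref{moment}, then there is $x_0\in\rn$ such that $u\,g(u)$ is a mixture of Gaussian densities with center $x_0$. In particular, $u(x_0+\cdot)$ is even and strictly decreasing on rays from the origin.
\end{theorem}

\begin{proof}
We are in (G), where $m$ is the image under $\Sigma_t$ of the product of $e^{-\lambda t}dt$ and the law of the Poisson process. The process $\Sigma_t$ has stationary, independent, positive semi-definite increments, and $\PP(\Sigma_1\ge I)>0$. So $\PP(\norm{\Sigma_t^{-1}}>1)$ decays exponentially in $t$. Since $\norm{e^{-V}}=1$, the assumption of Lemma~\ref{tree}\,(i) holds. As $g(0)=0$, the function $f^2$ is bounded by a multiple of $uf$, and hence $f\in L^2(\rn)$.

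Let $(T,X)$ be the tree of $u$. By \eqref{moment}, the field $X$ is tame. W.l.o.g., let $\E_*X_o=0$, and set $\sigma^2=\E_*\abs{X_o}^2$. For $\varepsilon>0$, take the field $X'$ from Lemma~\ref{reference}\,(ii) and the coupling from Lemma~\ref{coupling}. By \eqref{monotone} and \eqref{main}, we have $\E_*(X'_o\cdot Z_o)\ge0$. Hence
\begin{equation}\label{bound}
\E_*\abs{Z_o}^2\le\E_*(X_o\cdot Z_o)\le\sigma^2,
\end{equation}
and \eqref{main} gives
$$\E_*\big[(Z_o-Z_w)\cdot\Sigma_{ow}^{-1}(Z_o-Z_w)\big]\le2\varepsilon\sigma^2.$$
The law of $\Sigma_{ow}$ does not depend on $\varepsilon$. So $Z_o-Z_w\to0$ in probability as $\varepsilon\to0^+$.

Since $g(0)=0$, all degrees are at least two. Let $o=v_0,v_1,\dots$ be the non-backtracking random walk on $T$. By \eqref{mtp}, the network seen from the edge $v_iv_{i+1}$ is stationary under $\E_*$. Setting $\overline X_k=\frac1k\sum_{i<k}X_{v_i}$, we get
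$$\E_*(X_o\cdot Z_o)=\E_*(\overline X_k\cdot Z_o)+\frac1k\sum_{i<k}\E_*\big[X_{v_i}\cdot(Z_{v_i}-Z_o)\big].$$
For fixed $k$, the last sum tends to $0$ as $\varepsilon\to0^+$. Indeed, $Z_{v_i}-Z_o$ is bounded in $L^2$ and tends to $0$ in probability, while $X_{v_i}$ has a fixed law with finite second moment. The sequence $X_{v_i}$ is a stationary Markov chain with positive transition density, and is therefore ergodic. So $\overline X_k\to0$ in $L^2$ as $k\to\infty$. Combined with \eqref{bound}, this shows that $\E_*\abs{Z_o}^2\to0$ as $\varepsilon\to0^+$.

Thus the law of $X_o$ is a limit of mixtures of centered Gaussian measures with bounded second moments. Their random covariance matrices are tight. Hence $X_o$ is itself a centered Gaussian vector with a random covariance matrix $C$. Its density is a multiple of $u\,g(u)$ and is bounded. Applying Fatou's lemma to the measure of small balls about the origin, we see that $(\det C)^{-1/2}$ is integrable. So $u\,g(u)$ is a multiple of the continuous function $\E\,\varphi_C$, which is even and strictly decreasing on rays.
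\end{proof}

\end{document}
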